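\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\D{\mathcal{D}}
\def\Per{\mathrm{P}}
\def\TT{\mathsf{T}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\ext{\operatorname{ext}}
\def\Aut{\operatorname{Aut}}
\def\Stap{\operatorname{Stab}^\dag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability of spherical sheaves on K3 surfaces]
{Bridgeland stability of spherical sheaves on K3 surfaces via a reflected flow}
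\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every spherical sheaf on a complex projective K3 surface $X$, of any Picard rank, is stable for some stability condition in the distinguished component $\mathrm{Stab}^\dag(X)$, and that every simple semirigid sheaf is semistable for one. For simple sheaves, this answers a question of Li and Liu. For the remaining simple sheaves we determine the infimum of the mass up to a factor of two. We deduce that two spherical sheaves with the same Mukai vector differ by a deck transformation of $\mathrm{Stab}^\dag(X)$.

\vskip .3cm
\noindent{\it Key words.}
Bridgeland stability conditions, K3 surfaces, Simple sheaves, Spherical objects.

\vskip .3cm
\noindent{\it 2020 Mathematics Subject Classification.}
14F08 (14J28, 14J60).
\end{abstract}
\maketitle

%=========================================================
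\section{Introduction}
%=========================================================
\subsection{Spherical sheaves}
Let $X$ be a complex projective K3 surface and $\D=\D^b(\operatorname{Coh}X)$. An object $E$ is \emph{simple} if $\Hom(E,E)=\CC$. The Mukai vector $v$ of a simple sheaf satisfies $v^2=\ext^1(E,E)-2\geq-2$. The sheaf is \emph{spherical} when $v^2=-2$ and \emph{semirigid} when $v^2=0$.

In Picard rank one, a spherical bundle is slope stable by Mukai \cite{Muk87}. Huybrechts \cite[Chapter 16]{Huy16} asked whether, in higher Picard rank, a spherical bundle is still semistable for some polarization, and how to count the spherical bundles with a given Mukai vector. Li and Liu \cite[Examples 3.4 and 3.7]{LL23} found a spherical bundle that is unstable for every polarization, as well as infinitely many spherical bundles with one Mukai vector.

\subsection{The question of Bridgeland stability}
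Polarizations account for only a small part of the space of stability conditions \cite{Bri07,Bri08}. Accordingly, Li and Liu \cite[Question 3.6]{LL23} ask whether every spherical or semirigid object of $\D$ is semistable for some Bridgeland stability condition. Statements of this kind are known in the following situations:
\begin{itemize}
\item K3 surfaces of Picard rank one, by Bayer and Bridgeland \cite{BB17}.
\item K3 categories with at most one spherical object up to shift, in \cite{HMS08}.
\item Local models, where spherical objects are classified up to spherical twists: resolutions of $A_n$ singularities in \cite{IU05}, and categories of ADE type in \cite{BDL23,HW22}.
\end{itemize}
The flow of \cite{BB17} relies on the negative cone of the Mukai lattice having two components, which happens only in Picard rank one. In higher rank, the recent results \cite[Proposition 3.11]{Conv26} and \cite[Proposition 4.2]{Comp26} go in the opposite direction. They start from a stability condition, or a limit of such, and produce a spherical or semirigid object.

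\subsection{The case of sheaves}
We answer the question for simple sheaves, with no restriction on $X$. Let $\Stap(X)$ be the component constructed in \cite{Bri08}. Write the central charge of $\sigma\in\Stap(X)$ as $Z=\<a+ib,-\>$, and call $\sigma$ \emph{normalized} if $a,b$ are orthonormal for the Mukai pairing. The \emph{mass} of $E$ is $m_\sigma(E)=\sum|Z(E_i)|$, where the $E_i$ are its Harder--Narasimhan (HN) factors.

\begin{theorem}[Corollary~\ref{cor:sph} and Proposition~\ref{prop:nonneg}]\label{thm:main}
Let $E$ be a simple coherent sheaf on $X$, or more generally a simple object in the heart of some stability condition in $\Stap(X)$. Let $v$ be its Mukai vector.
\begin{itemize}
\item If $v^2=-2$, then $E$ is stable for some $\sigma\in\Stap(X)$.
\item If $v^2=0$, then $E$ is semistable for some $\sigma\in\Stap(X)$.
\item If $v^2>0$, then $\sqrt{v^2}\leq\inf_\sigma m_\sigma(E)\leq2\sqrt{v^2}$, where $\sigma$ runs over the normalized stability conditions in $\Stap(X)$.
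\end{itemize}
\end{theorem}

Let $\Gamma\subset\Aut\D$ be the group of autoequivalences that preserve $\Stap(X)$ and act trivially on $H^*(X,\ZZ)$.

\begin{theorem}[Proposition~\ref{prop:orbit} and Corollary~\ref{cor:finite}]\label{thm:orbit}
The twist along any spherical sheaf preserves $\Stap(X)$. Spherical sheaves with the same Mukai vector lie in one $\Gamma$-orbit, and all spherical sheaves on $X$ lie in finitely many orbits of $\Aut\D$.
\end{theorem}

The first assertion was known for Gieseker stable bundles and for line bundles on $(-2)$-curves \cite{Bri08,Har12}. The other two address Huybrechts' counting problem modulo autoequivalences.

The proof moves $b$ along a general line in the direction $v$. Whenever $E$ is about to leave the heart, a spherical twist reflects $a$ and keeps $E$ inside. The difficulty is that the walls are dense on this line, so $a$ could escape to infinity in finite time. We rule this out by showing that each reflection narrows the HN polygon of $E$ by an amount that controls the displacement of $a$. For $v^2\geq0$ we then fix the heart and vary $a$ alone.

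Twisting along an extremal stable factor is the method of \cite{BDL23} in finite type. Our treatment of subobjects follows the HN polytopes and reflection functors of \cite{BKT14}. Varying the real part of the central charge over a fixed heart is studied systematically in \cite{Li25}.

\subsection{The case of complexes}
We do not settle the question of Li and Liu for all complexes. By Theorem~\ref{thm:main}, a spherical complex is stable somewhere in $\Stap(X)$ if and only if $\phi^+(E)-\phi^-(E)<1$ somewhere in $\Stap(X)$. We do not prove that this inequality can always be achieved.

%=========================================================
\section{Preliminaries}
%=========================================================
\subsection{The category}
The algebraic Mukai lattice $\Lambda$ of $X$ is even of signature $(2,\rho)$, where $\rho$ is the Picard rank. Inside the pairing we write $F$ for $v(F)$, so that $\chi(F,G)=-\<F,G\>$. A \emph{root} is a class $\delta\in\Lambda$ with $\delta^2=-2$, and $s_\delta(x)=x+\<x,\delta\>\delta$ is its reflection. The twist \cite{ST01} along a spherical object $S$ is the autoequivalence
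\[
\TT_S(F)=\operatorname{Cone}\big(\mathrm{RHom}(S,F)\otimes S\to F\big).
\]
It acts on $\Lambda$ by $s_{v(S)}$, and $\TT_S(S)=S[-1]$.

If $F$ and $G$ lie in the heart of a bounded t-structure, Serre duality gives
\begin{equation}\label{eq:chi}
\chi(F,G)=\hom(F,G)-\ext^1(G,F)+\hom(G,F).
\end{equation}
In particular, a simple object $F$ in a heart has $v(F)^2\geq-2$.

\begin{lemma}\label{lem:nested}
Let $E$ be a simple object in a heart, and let $F\subset F'\subset E$ be subobjects with $\Hom(F,E/F')=0$. Then $\chi(F,E/F')\leq0$. The inequality is strict if $0\neq F=F'\neq E$.
\end{lemma}
\begin{proof}
Any composition $E\to E/F'\to F\to E$ has square zero, so it vanishes. Hence $\Hom(E/F',F)=0$, and $\chi(F,E/F')=-\ext^1(E/F',F)$ by \eqref{eq:chi}. In the last case the extension $0\to F\to E\to E/F\to0$ does not split.
\end{proof}

\subsection{Stability conditions}
A stability condition is written $\sigma=(Z,\cP)$ with $Z=\<\Omega,-\>$ and $\Omega=a+ib\in\Lambda_\CC$. The vectors $\Omega$ for which $a,b$ span a positive definite plane form two connected components. Let $\Per$ be the one containing $\exp(i\omega)$ for ample $\omega$, and let $\Per_0\subset\Per$ be the complement of the hyperplanes $\delta^\perp$ of all roots.

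\begin{theorem}[{\cite[Theorem 1.1]{Bri08}}]\label{thm:cover}
The map $\sigma\mapsto\Omega$ is a normal covering $\Stap(X)\to\Per_0$, and $\Gamma$ is its group of deck transformations.
\end{theorem}

For $\Omega\in\Per$ and $x\in\Lambda_\RR$, let $x_\Omega$ be the orthogonal projection of $x$ to the plane spanned by $a$ and $b$. We have a Euclidean norm and an inequality
\begin{equation}\label{eq:norm}
\|x\|^2_\Omega\coloneqq2x_\Omega^2-x^2,\qquad |\<x,y\>|\leq\|x\|_\Omega\|y\|_\Omega.
\end{equation}
Thus, given a compact subset of $\Per$ and a constant $C$, only finitely many roots satisfy $|\<\Omega,\delta\>|\leq C$ for some $\Omega$ in that subset. We refer to this as \emph{local finiteness}.

\begin{lemma}[{\cite[Lemma 2.7 and Remark 2.8]{BB17}}]\label{lem:local}
Let $F\in\cP(\phi)$. For $\sigma'=(Z',\cP')$ close to $\sigma$, the HN filtration of $F$ for $\sigma'$ is its HN filtration in the finite length category $\cP(\phi)$ for $Z'$.
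\end{lemma}

So the HN filtration of an object is only refined under a small deformation, and finitely many classes occur. A semistable object whose stable factors have proportional classes remains semistable nearby.

We call $b\in\Lambda_\RR$ \emph{irrational} if $\Lambda\cap b^\perp=0$.

\begin{lemma}\label{lem:heart}
Along a path in $\Stap(X)$ on which $b$ is constant and irrational, the heart $\cP(0,1]=\cP(0,1)$ is constant.
\end{lemma}
\begin{proof}
No semistable object has integral phase, and $\phi^\pm(F)$ are continuous for each $F\neq0$.
\end{proof}

\subsection{Horizontal masses}
From now on $E$ is as in Theorem~\ref{thm:main} and $v=v(E)$. Consider the open set
\[
U\coloneqq\{\sigma\in\Stap(X)\mid E\in\cP(0,1)\}.
\]
It is non-empty. Indeed, a sheaf lies in the tilted heart of $\sigma_{\beta,\omega}$ from \cite[Section 6]{Bri08} when $\omega^2>2$ and $\beta.\omega\ll0$, and a small rotation moves an object of $\cP(0,1]$ into $\cP(0,1)$. The set $U$ is preserved by the elements of $\widetilde{\mathrm{GL}}{}^+_2(\RR)$ that fix the heart, namely by
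\begin{equation}\label{eq:shear}
(a,b)\mapsto(\alpha a+\beta b,\gamma b),\qquad \alpha,\gamma>0,\quad\beta\in\RR.
\end{equation}

If $E_i$ are the HN factors of $E$, put
\[
m^\pm(\sigma)\coloneqq\sum_i\max\{\mp\Re Z(E_i),0\},\qquad M\coloneqq\max\{m^+,m^-\},\qquad L\coloneqq m^++m^-.
\]
These functions are continuous by Lemma~\ref{lem:local}. Since $m^--m^+=\<a,v\>$, we have
\begin{equation}\label{eq:LM}
|\<a,v\>|\leq M,\qquad L=2M-|\<a,v\>|.
\end{equation}
When $E$ lies in one of the hearts $\cP(0,1]$ and $\cP[0,1)$, the HN polygon gives
\begin{equation}\label{eq:max}
m^+=\max_{F\subset E}\big(-\<a,F\>\big),\qquad m^-=\max_{E\twoheadrightarrow Q}\<a,Q\>,
\end{equation}
with subobjects and quotients taken in that heart.

%=========================================================
\section{Reflection at a wall}
%=========================================================
We first check that the twists we need do not leave the distinguished component.

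\begin{lemma}\label{lem:twist}
Let $\sigma\in\Stap(X)$, and let $S\in\cP(1)$ be stable of class a root $\delta$. Suppose that $\Lambda\cap b^\perp=\ZZ\delta$. Then every object of $\cP(1)$ is a direct sum of copies of $S$, and $\TT_S$ preserves $\Stap(X)$.
\end{lemma}
\begin{proof}
The class of a stable $S'\in\cP(1)$ is a positive multiple of $\delta$. So $\chi(S,S')>0$, and $S'\cong S$ by \eqref{eq:chi}. The first claim follows from $\Ext^1(S,S)=0$.

\textbf{Step 1:} We show that $\cA\coloneqq\cP(0,1]$ equals $\TT_S^{-1}\cP[0,1)$.

We have $\TT_S^{-1}(S[-1])=S\in\cA$. Let $F\in\cP(0,1)$. Then $\Ext^2(F,S)=\Hom(S,F)^*=0$. The map $F\to\Hom(F,S)^*\otimes S$ is surjective, because $S$ has no proper non-zero subobject in $\cA$. Hence $\TT_S^{-1}F$ is an extension of its kernel by $\Ext^1(F,S)^*\otimes S$, and lies in $\cA$. Two nested hearts of bounded t-structures are equal.

\textbf{Step 2:} We join $\sigma$ to $\TT_S^{-1}\sigma$.

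Put $a_s=a+s\<a,\delta\>\delta$ for $s\in[0,1]$. Then $\<a_s,b\>=\<a,b\>$ and $a_s^2\geq a^2$, so $a_s+ib\in\Per$. Choose an irrational $e$ with $\<e,\delta\>>0$. By local finiteness, for small $\epsilon_0>0$ the rectangle
\[
a_s+i(b+\epsilon e),\qquad(s,\epsilon)\in[0,1]\times[0,\epsilon_0],
\]
lies in $\Per_0$ apart from its boundary point $(\frac12,0)$. It lifts to a family $\sigma_{s,\epsilon}$ with $\sigma_{0,0}=\sigma$.

Let $F\in\cA$. For small $\epsilon>0$ the phase of $S$ is less than $1$, so $F\in\cP_{0,\epsilon}(0,1)$. The vector $b+\epsilon e$ is irrational for all but countably many $\epsilon$, and then $F\in\cP_{1,\epsilon}(0,1)$ by Lemma~\ref{lem:heart}. In the limit, $F\in\cP_{1,0}[0,1]$.

Suppose that $F$ has an HN factor $G\in\cP_{1,0}(1)$. Since $\<a_1,\delta\>>0$, the stable factors of $G$ have classes in $\ZZ_{<0}\delta$. Then $G$ is $\sigma_{1,\epsilon}$-semistable of phase greater than $1$ for small $\epsilon>0$, which contradicts $\Hom(G,F)\neq0$. Therefore $\cA=\cP_{1,0}[0,1)$. By Step~1, $\sigma_{1,0}$ and $\TT_S^{-1}\sigma$ share this heart. They also have the same central charge, so they coincide.
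\end{proof}

The next statement contains the main estimate.

\begin{proposition}\label{prop:wall}
Let $\sigma_t$, $t\in(-\epsilon,0]$, be a path in $\Stap(X)$ with $b_t=b+tv$, where $\Lambda\cap b^\perp$ has rank at most one. Suppose that $\sigma_t\in U$ for $t<0$, and that $\sigma\coloneqq\sigma_0\notin U$.
\begin{enumerate}
\item If $\<b,v\>=0$ and $v^2=-2$, then $E$ is $\sigma$-stable.
\item If $\<b,v\>>0$, then there are a root $\delta\in b^\perp$ with $\<\delta,v\>\neq0$ and a stability condition $\sigma'\in U$ over $s_\delta(a)+ib$ such that
\begin{equation}\label{eq:jump}
m^\pm(\sigma')\leq m^\pm(\sigma),\qquad L(\sigma')\leq L(\sigma)-|\<a,\delta\>|.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
We have $E\in\cP[0,1]$, and some HN factor $F$ of $E$ has phase $0$ or $1$.

\textbf{Step 1:} We show that $\chi(F,E)>0$, and that only one of these two phases occurs.

The classes of the stable factors of $F$ lie in $\Lambda\cap b^\perp$, so $F$ is $\sigma_t$-semistable for $t$ near $0$. If its phase is $1$, then $\Hom(F,E)\neq0$. If its phase is $0$, then $\Hom(E,F)\neq0$. In both cases the $\sigma_t$-phase of $F$ lies in $(0,1)$ for small $t<0$. Thus $t\<v,F\>=\<b_t,F\>>0$, which says that $\chi(F,E)>0$. Factors of phases $0$ and $1$ would have classes on opposite rays, so they cannot both satisfy this inequality.

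In case (1) every HN factor has integral phase, so $E$ is semistable. Its stable factors have classes in $\ZZ_{>0}v$, so it is stable. For the rest of the proof we are in case (2).

\textbf{Step 2:} We construct $\sigma'$ when $F$ has phase $1$.

Now $E\in\cA=\cP(0,1]$ and $0\neq F\subsetneq E$. By Lemma~\ref{lem:nested},
\[
\chi(F,F)=\chi(F,E)-\chi(F,E/F)>0.
\]
Hence the class $\delta$ of a stable factor $S$ of $F$ has negative square, so it is a root. By Lemma~\ref{lem:twist}, $F=\Hom(S,E)\otimes S$, and $\sigma'\coloneqq\TT_S^{-1}\sigma$ lies in $\Stap(X)$ over $s_\delta(a)+ib$. The HN filtration of $E$ for $\sigma'$ corresponds to that of $E'\coloneqq\TT_SE$ for $\sigma$.

A non-zero map $E\to S$ would give a non-scalar endomorphism of $E$. So $\Ext^2(S,E)=0$, and there is an exact sequence in $\cA$
\begin{equation}\label{eq:twisted}
0\to E/F\to E'\to\Ext^1(S,E)\otimes S\to0.
\end{equation}
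Moreover $\Hom(S,E')=\Hom(S[1],E)=0$. Therefore $E'\in\cP(0,1)$, that is, $\sigma'\in U$.

\textbf{Step 3:} We prove \eqref{eq:jump} in this case.

Let $Q$ be a quotient of $E'$, and let $Q_0\subset Q$ be the image of $E/F$. By \eqref{eq:twisted}, $Q/Q_0\in\cP(1)$. As $Q_0$ is a quotient of $E$, we get $\<a,Q\>\leq\<a,Q_0\>\leq m^-(\sigma)$. Hence $m^-(\sigma')\leq m^-(\sigma)$ by \eqref{eq:max}. Since $v(E')=v-\chi(S,E)\delta$ and $\<a,\delta\><0$, it follows that
\[
m^+(\sigma')=m^-(\sigma')-\<a,E'\>\leq m^+(\sigma)-\chi(S,E)\,|\<a,\delta\>|.
\]
By Step~1, $\chi(S,E)\geq1$.

\textbf{Step 4:} We treat the case where $F$ has phase $0$.

Reverse the arrows in Steps 2 and 3, and work in the heart $\cP[0,1)$. Then $F$ is a quotient of $E$ and a sum of copies of a spherical $S\in\cP(0)$. We set $\sigma'=\TT_S\sigma$. The object $E'=\TT_S^{-1}E$ satisfies $\Hom(E',S)=0$ and fits into
\[
0\to\Ext^1(E,S)^*\otimes S\to E'\to\ker(E\to F)\to0.
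\]
Using subobjects in place of quotients, we see that $m^+$ does not increase and that $m^-$ drops by at least $|\<a,\delta\>|$.
\end{proof}

%=========================================================
\section{The reflected flow}
%=========================================================
\subsection{Construction}
We follow the equations
\begin{equation}\label{eq:flow}
b_t=b_0+tv,\qquad \dot a_t=-\frac{2\<a_t,v\>}{b_t^2}\,b_t .
\end{equation}
The factor $2$ matters only for the long time behaviour in Lemma~\ref{lem:long}. Put
\[
\ell=\<b,v\>,\qquad r=\<a,v\>,\qquad p=\<a,b\>,\qquad R=a^2-\frac{2p^2}{b^2}.
\]
Along \eqref{eq:flow} we have
\begin{equation}\label{eq:derivatives}
\frac{d}{dt}b^2=2\ell,\qquad\dot r=-\frac{2\ell}{b^2}\,r,\qquad\dot p=-r,\qquad\dot R=\frac{4p^2\ell}{(b^2)^2}.
\end{equation}
If $v^2=-2$, let $T=\ell_0/2$ and $I=[0,T]$. Otherwise let $T=\infty$ and $I=[0,\infty)$. For an initial point in $U$, we have $\ell_t=\ell_0+tv^2>0$ when $0\leq t<T$.

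\begin{proposition}\label{prop:flow}
There is a family $\sigma_t\in\Stap(X)$, $t\in I$, with the following properties.
\begin{enumerate}
\item The lattice $\Lambda\cap b_t^\perp$ has rank at most one, and is zero for all but countably many $t$.
\item For $t<T$ we have $\sigma_t\in U$.
\item The family is continuous and satisfies \eqref{eq:flow}, except at finitely many times in each bounded interval. At those times it jumps as in Proposition~\ref{prop:wall}(2).
\item The function $M(\sigma_t)$ is non-increasing. The functions $p_t$ and $R_t$ are continuous, and $R_t>1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1:} We choose the initial point.

By \eqref{eq:shear}, the open subset of $U$ where $R>1$ is non-empty. Choose $\sigma_0$ in it with $b_0$ irrational. A non-zero $x\in\Lambda\cap b_t^\perp$ has $\<v,x\>\neq0$ and determines $t$. If $y$ is another such class, then $\<v,y\>x-\<v,x\>y$ is orthogonal to $b_0$, so it is zero. This gives (1).

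Let $\Theta\subset I$ be the countable set consisting of $0$ and the times at which $b_t$ is not irrational. The equation for $a_t$ is linear. Its solution operators between times in $\Theta$, together with the reflections in roots, generate a countable subgroup of $\mathrm{GL}(\Lambda_\RR)$. After perturbing $a_0$, we may assume that
\begin{equation}\label{eq:generic}
\<g(a_0),\delta\>\neq0\quad\text{for all $g$ in this subgroup and all roots $\delta$.}
\end{equation}

\textbf{Step 2:} We define the family.

Lift the solution of \eqref{eq:flow} to $\Stap(X)$ until it first leaves $U$. If this happens before time $T$, jump by Proposition~\ref{prop:wall}(2) and repeat. As $U$ is open, the jump times are strictly increasing.

A jump changes none of $a^2$, $p$ and $b$. By \eqref{eq:derivatives}, $b_t^2$ and $R_t$ are therefore non-decreasing, and
\begin{equation}\label{eq:det}
a^2b^2-p^2\geq Rb^2>b_0^2>0.
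\end{equation}
So the path stays in $\Per$. It stays in $\Per_0$ by \eqref{eq:generic}, and the lifts exist by Theorem~\ref{thm:cover}.

\textbf{Step 3:} We show that $M$ is non-increasing.

At a jump this is \eqref{eq:jump}. Between jumps the sign of $r$ is constant by \eqref{eq:derivatives}. Suppose that $r\geq0$, so $M=m^-$, and fix $t$. By Lemma~\ref{lem:local}, for small $h>0$ we have $m^-(\sigma_{t+h})=\<a_{t+h},Q\>$, where $Q$ is a quotient of $E$ in the heart of $\sigma_t$ whose class lies in a fixed finite set. Since $\<b_t,Q\>\geq0$,
\[
m^-(\sigma_{t+h})=\<a_t,Q\>-\frac{2r_th}{b_t^2}\<b_t,Q\>+o(h)\leq m^-(\sigma_t)+o(h).
\]
A continuous function with this property is non-increasing. When $r\leq0$, use $m^+$ and subobjects.

\textbf{Step 4:} We show that the jump times do not accumulate.

Suppose that jumps occur at a bounded sequence of times $t_1<t_2<\cdots$, with roots $\delta_k$. Put $c_k=|\<a_{t_k},\delta_k\>|$. In this step $t<\sup t_k$, and constants do not depend on $t$ or $k$.

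By Step~3 and \eqref{eq:LM}, $r$ is bounded. Between jumps, $L=2M-|r|$ grows at rate at most $2|r|\ell/b^2$, which is bounded. Since $L\geq0$, the estimate \eqref{eq:jump} gives
\begin{equation}\label{eq:sum}
\sum_kc_k<\infty.
\end{equation}

By \eqref{eq:derivatives}, $p$ and $R$ are bounded. Together with \eqref{eq:det}, this keeps the Gram matrix of $(a_t,b_t)$ in a compact set of positive definite matrices. Hence the norms $\|\delta_k\|_{\Omega_{t_k}}$ are bounded, both before and after the jump. For each fixed $x\in\Lambda_\RR$ we also get
\[
\|x\|_{\Omega_t}\leq C_xf(t),\qquad\text{where }f(t)\coloneqq1+|\<a_t,x\>|.
\]
The $k$-th jump changes $\<a,x\>$ by $\<a,\delta_k\>\<\delta_k,x\>$. By \eqref{eq:norm}, it multiplies $f$ by at most $1+C'_xc_k$. Between jumps, $\<a_t,x\>$ has bounded derivative. So $f$ is bounded by \eqref{eq:sum}.

Letting $x$ run over a basis, we find that $a_t$ is bounded. Thus $\Omega_t$ stays in a compact subset of $\Per$. By local finiteness there are only finitely many distinct $\delta_k$. This is a contradiction, because $\delta_k$ determines $t_k$.
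\end{proof}

\begin{corollary}\label{cor:sph}
If $v^2=-2$, then $E$ is stable for some $\sigma\in\Stap(X)$ with $\Lambda\cap b^\perp=\ZZ v$.
\end{corollary}
\begin{proof}
We have $\<b_T,v\>=0$, so $\sigma_T\notin U$. Apply Proposition~\ref{prop:wall}(1) at time $T$.
\end{proof}

\subsection{Long time behaviour}
When $v^2\geq0$, the flow brings $v$ close to the line spanned by $b$ and keeps $M$ bounded.

\begin{lemma}\label{lem:long}
Suppose that $v^2\geq0$. There is a sequence of normalized stability conditions $\tau_n\in U$, over $\Omega_n=a_n+ib_n$ with $b_n$ irrational, such that $M(\tau_n)$ is bounded and
\[
\<b_n,v\>\to\sqrt{v^2},\qquad \big\|v-\<b_n,v\>b_n\big\|_{\Omega_n}\to0.
\]
\end{lemma}
\begin{proof}
Use \eqref{eq:shear} to replace $\sigma_t$ by the normalized $\hat\sigma_t\in U$ with
\[
\hat a=\frac{1}{N}\Big(a-\frac{p}{b^2}b\Big),\qquad\hat b=\frac{b}{\sqrt{b^2}},\qquad N^2=a^2-\frac{p^2}{b^2}\geq R>1.
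\]
Then $\<\hat a,v\>=(r-p\ell/b^2)/N$, and $M(\hat\sigma_t)\leq M(\sigma_t)+|p|\ell/b^2$ by \eqref{eq:max}.

We have $b_t^2=b_0^2+2t\ell_0+t^2v^2$. So $\<\hat b,v\>\to\sqrt{v^2}$ as $t\to\infty$, and $t\ell/b^2$ has a positive finite limit. The function $p$ is Lipschitz, since $\dot p=-r$ is bounded. Hence $p\ell/b^2$ and $M(\hat\sigma_t)$ are bounded. We claim that $\liminf|\<\hat a,v\>|=0$.

\noindent\textbf{Case A.} $R$ is unbounded. Then $N\to\infty$, and the claim follows.

\noindent\textbf{Case B.} $R$ is bounded. By \eqref{eq:derivatives}, $\int_1^\infty p^2t^{-3}\,dt<\infty$. For a Lipschitz function this forces $p=o(t)$, so $p\ell/b^2\to0$. It remains to see that $\liminf|r|=0$.

Suppose that $|r|\geq\epsilon>0$ for all large $t$. The sign of $r=m^--m^+$ can change only at a jump. As neither $m^+$ nor $m^-$ increases there, each change of sign lowers $M$ by at least $\epsilon$. So the sign is eventually constant. Then $\dot p=-r$ contradicts $p=o(t)$.

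Choose times $t_n\to\infty$ with $\<\hat a,v\>\to0$. By Proposition~\ref{prop:flow}(1) and (3), we may take every $b_{t_n}$ irrational. Put $\tau_n=\hat\sigma_{t_n}$. The square of the norm in the statement is $2\<a_n,v\>^2+\<b_n,v\>^2-v^2$, which tends to zero.
\end{proof}

%=========================================================
\section{Descent in a fixed heart}
%=========================================================
In this section we prove the two remaining cases of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:nonneg}
If $v^2=0$, then $E$ is semistable for some $\sigma\in\Stap(X)$. If $v^2>0$, then the infimum of $m_\sigma(E)$ over normalized $\sigma\in\Stap(X)$ lies in $[\sqrt{v^2},2\sqrt{v^2}]$.
\end{proposition}

\subsection{Polytopes of subobjects}\label{sec:polytope}
Fix a normalized point of $U$ over $a^\circ+ib$ with $b$ irrational, and let $\cA$ be its heart. The space $b^\perp\subset\Lambda_\RR$ has signature $(1,\rho)$. Let $\HH$ be the sheet of $\{a\in b^\perp\mid a^2=1\}$ through $a^\circ$, with its hyperbolic distance $d$. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:heart}, every $a\in\HH$ gives a normalized $\sigma_a\in U$ with heart $\cA$. Write $\|\cdot\|_a$ for the norm \eqref{eq:norm}. A Lorentz boost of length $d$ has operator norm $e^d$, so
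\begin{equation}\label{eq:boost}
\|x\|_a\leq e^{d(a,a^\circ)}\|x\|_{a^\circ}.
\end{equation}

Fix $y\in\Lambda_\RR$ with $\<b,y\>=1$, and put
\[
\bar F\coloneqq v(F)-\<b,F\>y\in b^\perp,\qquad w(a)\coloneqq\max_{F\subset E}\big(-\<a,\bar F\>\big)\geq0.
\]
Let $\phi\in(0,1)$ be the phase of $\<a+ib,y\>$. For $\sigma_a$-semistable $F\in\cA$, the number $-\<a,\bar F\>$ has the sign of $\phi(F)-\phi$. Hence the maximum is attained exactly on the set $\Sigma(a)$ of subobjects with $F\in\cP[\phi,1)$ and $E/F\in\cP(0,\phi]$. Their classes are partial sums of the classes of the stable factors of $E$, so they are finite in number. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:wlocal}
w(a')=\max_{F\in\Sigma(a)}\big(-\<a',\bar F\>\big)\qquad\text{for $a'$ near $a$.}
\end{equation}

Let $K$ be the convex hull of the points $\bar F$ with $F\in\Sigma(a)$. It is parallel to the negative definite space $\{a,b\}^\perp$, so the function $x\mapsto x^2$ has a unique maximum $\nu$ on $K$. Let $K'$ be the smallest face of $K$ containing $\nu$, let $W$ be its space of directions, and put $\Sigma'=\{F\in\Sigma(a)\mid\bar F\in K'\}$. Then
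\begin{equation}\label{eq:nu}
\<\nu,x\>\leq\nu^2\ \text{ for }x\in K,\qquad\<\nu,x\>=\nu^2\ \text{ for }x\in K'.
\end{equation}
Moreover, $\nu$ is an average with strictly positive weights of the points $\bar F$, $F\in\Sigma'$.

\begin{lemma}\label{lem:face}
The set $\Sigma'$ has a smallest element $F_0$ and a largest element $F_1$. For all $F\in\Sigma'$,
\[
\Hom(F_0,E/F)=0=\Hom(F,E/F_1).
\]
The space $W$ is spanned by vectors $\bar G$, where $G=F'/F$ is simple and $F\subset F'$ lie in $\Sigma'$.
\end{lemma}
\begin{proof}
Suppose that $F,F'\in\Sigma'$ and that $H,H'\subset E$ satisfy
\begin{equation}\label{eq:modular}
v(H)+v(H')=v(F)+v(F').
\end{equation}
Then $H,H'\in\Sigma(a)$ by maximality, and $H,H'\in\Sigma'$ because $K'$ is a face.

Taking $H=F\cap F'$ and $H'=F+F'$ shows that $\Sigma'$ is closed under intersections and sums. Its chains are finite, since $\<b,-\>$ is strictly increasing along them. So $F_0$ and $F_1$ exist.

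For a map $F\to E/F'$, its kernel $H$ and the preimage $H'\subset E$ of its image satisfy \eqref{eq:modular}. The map is therefore zero if $F=F_0$ or $F'=F_1$.

Finally, let $F\subsetneq F'$ be adjacent in $\Sigma'$. An endomorphism of $F'/F$ has kernel $H/F$ and image $H'/F$ with \eqref{eq:modular}, so it is zero or invertible. Thus $F'/F$ is simple. Every member of $\Sigma'$ is joined to $F_0$ by a chain of adjacent pairs.
\end{proof}

The next lemma is an instance of Ekeland's variational principle \cite{Eke74}.

\begin{lemma}\label{lem:ekeland}
For every $\eta>0$ there is $a\in\HH$ with
\[
w(a)\leq w(a^\circ),\qquad d(a,a^\circ)\leq w(a^\circ)/\eta,\qquad w(a)^2-\nu^2\leq\eta^2.
\]
\end{lemma}
\begin{proof}
Let $a$ minimize the proper continuous function $w+\eta\,d(-,a^\circ)$. The first two inequalities are immediate. The vector $\xi=\nu+w(a)a$ is tangent to $\HH$ at $a$, and its length $\lambda$ satisfies $\lambda^2=w(a)^2-\nu^2$. By \eqref{eq:wlocal} and \eqref{eq:nu}, the derivative of $w$ along $-\xi$ is
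\[
\max_{x\in K}\<\xi,x\>=\nu^2-w(a)^2=-\lambda^2.
\]
Minimality gives $-\lambda^2+\eta\lambda\geq0$.
\end{proof}

\subsection{The semirigid and positive cases}
\begin{proof}[Proof of Proposition~\ref{prop:nonneg}]
Fix $\eta>0$. We apply Section~\ref{sec:polytope} to each $\tau_n$ of Lemma~\ref{lem:long}, and drop the index $n$. Put $\ell=\<b,v\>$ and $u=v-\ell b$. Take $y=v/\ell$ if $v^2=0$, and $y=b$ if $v^2>0$. In both cases $w(a^\circ)\leq M(\tau_n)+|\<a^\circ,v\>|$ is bounded in $n$. Let $a$ be the point given by Lemma~\ref{lem:ekeland}. By \eqref{eq:boost}, as $n\to\infty$,
\begin{equation}\label{eq:limits}
w(a)\text{ is bounded},\qquad\ell\to\sqrt{v^2},\qquad\|u\|_a\to0,\qquad\<a,v\>\to0.
\end{equation}

\noindent\textbf{Case 1.} Assume that $v^2=0$, and take $\eta^2=2^{-\rho}$.

By \eqref{eq:limits}, $\|v\|_a\to0$. A $\sigma_a$-stable factor $S$ of $E$ satisfies
\[
v(S)^2\geq-2,\qquad0<\<b,S\>\leq\ell,\qquad|\<a,S\>|\leq M(\sigma_a)\leq w(a)+|\<a,v\>|.
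\]
So $\|S\|_a$ is bounded uniformly. By \eqref{eq:norm}, the integer $\<S,v\>$ vanishes for all such $S$ once $n$ is large. Fix such an $n$. Then the classes of the members of $\Sigma(a)$ lie in $v^\perp$. On $v^\perp$, the operation $F\mapsto\bar F$ preserves the pairing.

Suppose that $w(a)>0$. Then $\bar F_0\neq0$, so $F_0\neq0,E$. For $F\in\Sigma'$, Lemmas \ref{lem:face} and \ref{lem:nested} give
\[
\<\bar F_0,\bar F\>=\<F_0,F\>=\chi(F_0,E/F)\leq0,
\]
with strict inequality for $F=F_0$. Averaging and using \eqref{eq:nu}, we obtain $\nu^2=\<\bar F_0,\nu\><0$.

Choose a basis $\bar G_1,\dots,\bar G_k$ of $W$ as in Lemma~\ref{lem:face}. The space $W$ is negative definite and the $G_i$ are simple, so $k\leq\rho$ and $\bar G_i^2=-2$. By Hadamard's inequality, the Gram determinant $\Delta$ of this basis satisfies $0<|\Delta|\leq2^\rho$. We have $\bar F_0-\nu\in W$ and $\nu\perp W$. Hence the Gram determinant of $\bar F_0,\bar G_1,\dots,\bar G_k$ equals $\nu^2\Delta$. It is an integer, so $\nu^2\leq-2^{-\rho}$.

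This gives $w(a)^2-\nu^2>\eta^2$, against Lemma~\ref{lem:ekeland}. So $w(a)=0$. For our choice of $y$, this means that no subobject of $E$ has larger phase than $E$. Thus $E$ is $\sigma_a$-semistable.

\noindent\textbf{Case 2.} Assume that $v^2>0$.

For every normalized $\sigma$ we have $m_\sigma(E)^2\geq|Z(E)|^2=v_\Omega^2\geq v^2$, which is the lower bound.

For the upper bound, note that $w(a)=m^+(\sigma_a)$ and $\bar E=u$. For $F\in\Sigma'$ we have $\<b,F\>+\<b,E/F_1\>\leq\ell$. Lemmas \ref{lem:face} and \ref{lem:nested} give
\[
0\leq\<F,E/F_1\>=\<\bar F,u-\bar F_1\>+\<b,F\>\<b,E/F_1\>\leq\<\bar F,u-\bar F_1\>+\frac{\ell^2}{4}.
\]
Averaging yields $\nu^2\leq\<\nu,u\>+\ell^2/4$. By Lemma~\ref{lem:ekeland}, $\|\nu\|_a^2=2w(a)^2-\nu^2$ is bounded, and
\[
w(a)^2\leq\eta^2+\|\nu\|_a\|u\|_a+\frac{\ell^2}{4}.
\]
Now $m_{\sigma_a}(E)\leq\ell+L(\sigma_a)=\ell+2w(a)+\<a,v\>$. By \eqref{eq:limits}, the infimum of the mass is at most $\sqrt{v^2}+\sqrt{v^2+4\eta^2}$. Let $\eta$ tend to zero.
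\end{proof}

%=========================================================
\section{Spherical sheaves up to autoequivalence}
%=========================================================
We now deduce Theorem~\ref{thm:orbit}. Once a spherical object is stable, we can make its mass smaller than that of every other root. It then remains stable while we move along its hyperplane.

\begin{proposition}\label{prop:orbit}
Let $E$ and $E'$ be spherical objects, each lying in the heart of some stability condition in $\Stap(X)$. Then $\TT_E$ preserves $\Stap(X)$. If $v(E)=v(E')$, then $E'\cong\Phi(E)$ for some $\Phi\in\Gamma$.
\end{proposition}
\begin{proof}
Take $\sigma$ from Corollary~\ref{cor:sph}. Either $E$ or $E[1]$ is stable of phase $1$, so Lemma~\ref{lem:twist} gives the first claim.

For the second, consider the set
\[
V=\{\Omega\in\Per\mid|\<\Omega,v\>|<|\<\Omega,\delta\>|\text{ for all roots }\delta\neq\pm v\},
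\]
which is open by local finiteness. The set $Y=V\cap v^\perp$ is the complement of a locally finite union of complex hyperplanes in the connected manifold $\Per\cap v^\perp$, so it is connected. Let $V'$ be the component of $V$ containing $Y$. Then $V'\setminus Y$ is a connected open subset of $\Per_0$.

The stable factors of a spherical object are spherical \cite[Lemma 2.6]{BB17}. Over $V'\setminus Y$ no root has smaller $|Z|$ than $v$, so $E$ cannot be strictly semistable there. Stability of $E$ is thus an open and closed condition over $V'\setminus Y$.

Lift the path $a+\frac s2\<a,v\>v+ib$, $0\leq s<1$, starting at $\sigma$. It lies in $\Per_0$ and tends to a point of $Y$. Since $\Lambda\cap b^\perp=\ZZ v$, the object $E$ cannot become strictly semistable along it. Hence $E$ is stable for some $\tau$ over $V'\setminus Y$. In the same way, $E'$ is stable for some $\tau'$ over $V'\setminus Y$.

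By lifting a path in $V'\setminus Y$, we may assume that $\tau$ and $\tau'$ have the same central charge. Theorem~\ref{thm:cover} provides $\Phi\in\Gamma$ with $\Phi\tau=\tau'$. After composing $\Phi$ with an even shift, $\Phi(E)$ and $E'$ are $\tau'$-stable of the same phase. As $\chi(\Phi(E),E')=2$, they are isomorphic by \eqref{eq:chi}.
\end{proof}

\begin{corollary}\label{cor:finite}
The spherical sheaves on $X$ lie in finitely many orbits of $\Aut\D$.
\end{corollary}
\begin{proof}
An isometry of $\Lambda$ that preserves $\Per$ and acts trivially on the discriminant group extends to an orientation preserving Hodge isometry of $H^*(X,\ZZ)$. Such an isometry is induced by an autoequivalence \cite[Chapter 16]{Huy16}. So the image of $\Aut\D$ in $\mathrm{O}(\Lambda)$ has finite index, and it has finitely many orbits on the set of roots.

These isometries are in fact induced by autoequivalences that preserve $\Stap(X)$ \cite{Har12}. Such autoequivalences preserve the class of objects in Proposition~\ref{prop:orbit}. By that proposition, two spherical sheaves whose Mukai vectors lie in one orbit are related by an autoequivalence.
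\end{proof}

%=========================================================
\end{document}
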